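\documentclass{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newcommand{\Sone}{\mathbb S^1}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ball}{\mathbb B}
\newcommand{\A}{\mathcal A}
\newcommand{\TN}{\mathcal T_N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\DimH}{\dim_{\mathrm H}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\eps}{\varepsilon}
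\DeclareMathOperator{\dist}{dist}

\title{Optimal H\"older Regularity and Interior of\\ Higher Dimensional Solenoidal Attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the maps $T(x,y)=(\ell x,Ay+\phi(x))$ of $\Sone\times\R^d$, where $A$ is any invertible matrix with $\rho(A)<1$. In the whole range $\ell|\det A|>1$, we prove that the SRB measure has a H\"older continuous density for almost every H\"older $\phi$, and that the attractor has non-empty interior for an open and dense set of $\phi$. For prevalent $\phi\in C^r$, $r\ge1$, the density is $C^s$ for all $s<\min\{r,s_*\}$, where $\ell|\det A|=\rho(A^{-1})^{2s_*}$, and this threshold cannot be raised. The exponent $s_*$ had been reached only in the Sobolev scale. We also obtain the expected dimension and the optimal Fourier decay on every fiber. The proofs rest on a count of resonances among any number of inverse branches.
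\end{abstract}

\section{Introduction}\label{sec:intro}

The statistics of Lebesgue-typical orbits near a hyperbolic attractor are described by its SRB measure. This measure is regular along unstable manifolds, but in the stable directions it is often singular. If the map is non-invertible and expands volume, different sheets of the attractor are forced to overlap, and their superposition may produce a density. Two questions then arise: how smooth is this density, and does the attractor contain an open set?

We answer both questions for typical members of the family
\[
T:\Sone\times\R^d\to\Sone\times\R^d,\qquad T(x,y)=(\ell x,\,Ay+\phi(x)).
\]
Here $\ell\ge2$ is an integer, $A\in GL_d(\R)$ has spectral radius $\rho(A)<1$, and $\phi:\Sone\to\R^d$ is continuous. We write $C^r=C^r(\Sone,\R^d)$, meaning the H\"older class when $r$ is not an integer. Let $\Lambda^\phi$ be the attractor and $\mu_\phi$ the SRB measure, and let $\Lambda^\phi_x$ and $\mu_{\phi,x}$ be their fibers over $x$. Section \ref{sec:setting} defines these explicitly for every $x$.

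Scaling limits the size of the attractor. Let $\rho_1\ge\dots\ge\rho_d$ be the moduli of the eigenvalues of $A$, and put $\Phi(s)=\rho_1\cdots\rho_k\rho_{k+1}^{s-k}$ for $k\le s\le k+1$. Falconer's affinity dimension \cite{Fal} is
\[
\dim_L(A,\ell)=\max\{s\in[0,d]:\ \ell\,\Phi(s)\ge1\}.
\]
The following bound is known; see \cite[Proposition 1]{GPU}.

\begin{proposition}\label{prop:upper}
For every $x$, $\DimH\Lambda^\phi_x\le\dim_L(A,\ell)$. If $\phi$ is Lipschitz, then $\DimH\Lambda^\phi\le1+\dim_L(A,\ell)$.
\end{proposition}

The Jacobian $J=\ell|\det A|$ separates the \emph{thin} regime $J<1$, where the attractor has zero volume, from the \emph{fat} regime $J>1$. Two further exponents will appear:
\[
s_*=\frac{\log J}{2\log\rho(A^{-1})},\qquad \kappa_*=\frac{\log \ell}{2\log\rho(A^{-1})}.
\]

For $d=1$ and $J>1$, Tsujii \cite{Tsu} proved that $\mu_\phi$ is generically absolutely continuous. Avila, Gou\"ezel and Tsujii \cite{AGT} showed that the density is generically in the Sobolev space $H^s$ for $s<\min\{s_*,r-2\}$. Bocker and Bortolotti \cite{BB} extended this to higher dimensional bases. The closest work to ours is that of Galli, Passaglia and Ulliana \cite{GPU}, who allow every $d$ and every $A$. For $r>(d+3)/2$ they introduce a derivative dispersion condition and show that it is typical. It gives $\DimH\mu_\phi=1+\dim_L(A,\ell)$ in the thin regime. In the fat regime it gives an $H^s$ density for $s<\min\{s_*,r-(d+3)/2\}$. For real analytic $\phi$, Ren proved dimension dichotomies when $d=1$ \cite{Ren1} and when $d=2$ and $A$ is conformal \cite{Ren2}. Leclerc and Ren \cite{LR} proved polynomial Fourier decay of the SRB measure for analytic systems with one-dimensional fibers.

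Pointwise information is scarcer. Through the Sobolev embedding, the results above yield a continuous density only if $s_*>(d+1)/2$, that is, $J>\rho(A^{-1})^{d+1}$. In this way \cite{AGT} obtains non-empty interior for $d=1$, $A=\lambda$ and $\ell\lambda^3>1$. Bam\'on, Kiwi, Rivera-Letelier and Urz\'ua \cite{BKRU} obtain it for $\lambda$ close to $1$. A remark in \cite{AGT} records an announcement by Bam\'on, Kiwi and Rivera-Letelier that area expansion generically suffices for hyperbolic endomorphisms of the annulus. We do not know of a published proof.

The Sobolev estimates compare two inverse branches at a time. We compare any even number of them. After averaging over perturbations of $\phi$, a tuple of branches contributes only if it is \emph{resonant}. We show that resonant tuples are hardly more numerous than tuples whose branches agree in pairs. This gives square root cancellation at every point, and so avoids the loss in the Sobolev embedding.

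Several ingredients are borrowed. Testing branches with bumps placed on backward orbits comes from Tsujii \cite{Tsu}. Deriving uniform bounds from high moments is classical for random series \cite{Kah}. B\'ar\'any and Rams \cite{BR} proved H\"older continuity of the density for random self-similar measures, where every branch has its own independent randomness. Here all branches share finitely many parameters. The covering property behind Theorem \ref{thm:C} is the standard source of robust interior; see \cite{BKRU,Volk}.

Let $\TN$ be the space of $\R^d$-valued trigonometric polynomials of degree at most $N$. We say that a property holds for \emph{almost every} $\phi\in C^r$ if there is $N$ such that, for every $\phi\in C^r$,
\[
\Leb\{\psi\in\TN:\ \text{the property fails for }\phi+\psi\}=0.
\]
This is the notion used in \cite{AGT,GPU}, with explicit perturbations. In our theorems every large $N$ works, and how large depends only on $A$, $\ell$ and the exponents in the statement. In particular, they apply to Lebesgue almost every trigonometric polynomial of large degree.

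To treat all exponents at once we use prevalence \cite{HSY}. A set is \emph{prevalent} if it contains a Borel set all of whose translates have full mass for one compactly supported probability measure. Countable intersections of prevalent sets are prevalent. Each estimate below, with fixed constants and non-integer H\"older exponents, defines a closed set of $\phi$. Hence for prevalent $\phi$ the conclusions hold for all admissible exponents together.

\begin{letterthm}\label{thm:A}
Let $A$ and $\ell$ be arbitrary.
\begin{enumerate}
\item For almost every $\phi\in C^1$, $\DimH\mu_\phi=\DimH\Lambda^\phi=1+\dim_L(A,\ell)$.
\item Let $r>0$ and $0<s<\dim_L(A,\ell)$. For almost every $\phi\in C^r$ there is $C$ such that $\mu_{\phi,x}(\Ball(y,t))\le Ct^s$ for all $x\in\Sone$, $y\in\R^d$ and $t>0$.
\end{enumerate}
Thus, for prevalent $\phi\in C^r$, every fiber satisfies $\DimH\mu_{\phi,x}=\DimH\Lambda_x^\phi=\dim_L(A,\ell)$.
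\end{letterthm}

Our main result is the following.

\begin{letterthm}\label{thm:B}
Let $J>1$, $r>0$ and $0<s<s_*$. For almost every $\phi\in C^r$, the measure $\mu_\phi$ has a H\"older continuous density $\Psi_\phi$, and $\sup_x\|\Psi_\phi(x,\cdot)\|_{C^s(\R^d)}<\infty$. If moreover $r\ge1$ and $s<r$, then
\[
\Psi_\phi\in C^s(\Sone\times\R^d)\qquad\text{for almost every }\phi\in C^r.
\]
\end{letterthm}

Since $\Psi_\phi$ has compact support, this also gives $\Psi_\phi\in H^s$ for $r\ge1$ and $s<\min\{r,s_*\}$. It shows too that $\Lambda^\phi$ is the closure of its interior. The existence of interior is stable under perturbation.

\begin{letterthm}\label{thm:C}
Let $J>1$. There is an open set $\cO\subset C^0$ such that $\Lambda^\phi$ has non-empty interior for all $\phi\in\cO$, and such that, for every $r>0$, almost every $\phi\in C^r$ lies in $\cO$. In particular, for every $r\ge0$, the attractor has non-empty interior for an open and dense set of $\phi\in C^r$.
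\end{letterthm}

\begin{letterthm}\label{thm:D}
Let $A$ and $\ell$ be arbitrary, $r>0$ and $0<\kappa<\kappa_*$. For almost every $\phi\in C^r$,
\begin{equation}\label{eq:decay}
\sup_{x\in\Sone}\ \sup_{\eta\in\R^d}\ |\eta|^\kappa\,|\widehat{\mu_{\phi,x}}(\eta)|<\infty .
\end{equation}
\end{letterthm}

If $J\le1$ and all eigenvalues of $A$ have the same modulus, then $2\kappa_*=\dim_L(A,\ell)$. In that case, for prevalent $\phi$, every fiber $\Lambda_x^\phi$ is a Salem set.

The exponents in Theorems \ref{thm:B} and \ref{thm:D} are optimal.

\begin{letterthm}\label{thm:E}
Let $r>0$. None of the following properties is prevalent in $C^r$:
\begin{enumerate}
\item $\mu_\phi\in L^2(\Sone,H^{s_*}(\R^d))$, when $J>1$;
\item $\mu_\phi$ has a $C^s$ density, for a given $s>r$;
\item the bound \eqref{eq:decay}, for a given $\kappa>\kappa_*$.
\end{enumerate}
\end{letterthm}

A $C^s$ density with $s>s_*$ has the first property. So, for $J>1$ and $r\ge1$, the supremum of the $s$ for which a $C^s$ density is prevalent in $C^r$ equals $\min\{r,s_*\}$.

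\begin{example}
On $\Sone\times\C$ consider $T(x,y)=(3x,\lambda y+e^{2\pi ix}+\psi(x))$. For every $\lambda\in(3^{-1/2},1)$ and almost every trigonometric polynomial $\psi$ of large degree, the SRB density is continuous and the attractor has interior. For $0<\lambda<3^{-1/2}\approx0.58$ the attractor has zero volume. The Sobolev embedding would require $\lambda>3^{-1/5}\approx0.80$.
\end{example}

Some questions remain open. Unlike \cite{AGT,GPU}, we give no criterion that applies to one prescribed $\phi$, and we do not claim that $C^s$ regularity is an open property. For items 1 and 3 of Theorem \ref{thm:E} we prove failure on a set of perturbations of positive measure, not of full measure. We also do not decide absolute continuity when $J=1$.

\paragraph{Structure of the Paper} Section \ref{sec:setting} introduces resonances and states three general results, Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3}. Section \ref{sec:proofs} deduces from them everything stated above. Section \ref{sec:count} counts resonances and proves Theorem \ref{thm:1}. Section \ref{sec:moments} turns this count into the moment bounds of Theorem \ref{thm:2}. Section \ref{sec:energy} proves Theorem \ref{thm:3}, on which optimality rests.

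\section{Setting and Results}\label{sec:setting}

A linear change of the variable $y$ preserves $\TN$ and all our statements. We may therefore assume that $\theta:=\|A\|<1$ in the Euclidean norm. We put $B=A^T$ and $\tau(x)=\ell x$ on $\Sone=\R/\Z$. The letter $C$ denotes constants that may change from line to line.

\subsection{Symbolic Setting}

Let $\A=\{0,\dots,\ell-1\}$, and let $\nu$ be the uniform Bernoulli measure on $\A^\infty$. The prefix of length $i$ of a word $\ba$ is $[\ba]_i$. For $\ba\in\A^n$ and $x\in\R$, put
\[
\ba(x)=\ell^{-n}(x+a_1+a_2\ell+\dots+a_n\ell^{n-1}).
\]
Modulo $1$, these points are the preimages of $x$ under $\tau^n$, and they are $\ell^{-n}$-separated. We have $(\ba\bb)(x)=\bb(\ba(x))$. For a finite or infinite word $\ba$, define
\[
S_\phi(x,\ba)=\sum_{i\ge1}A^{i-1}\phi([\ba]_i(x)),
\]
where $i$ runs up to the length of $\ba$. For $\ba\in\A^n$,
\begin{equation}\label{eq:cocycle}
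S_\phi(x,\ba\bb)=S_\phi(x,\ba)+A^nS_\phi(\ba(x),\bb).
\end{equation}
The fiber $\Lambda_x^\phi$ is the image of $\A^\infty$ under $S_\phi(x,\cdot)$, and $\mu_{\phi,x}$ is the image of $\nu$. Both are $1$-periodic in $x$. The SRB measure projects to Lebesgue measure on $\Sone$ and has conditional measures $\mu_{\phi,x}$; see \cite{Tsu,GPU}.

From now on $\phi$ is fixed and $\psi$ ranges over $\TN$, which carries the supremum norm $\|\psi\|$. The symbols $S$, $\mu$ and $\mu_x$ refer to $\phi+\psi$. Thus $S=S_\phi+S_\psi$, and
\[
\widehat{\mu_x}(\eta)=\int e^{-i\eta\cdot S(x,\ba)}\,d\nu(\ba).
\]
If $\phi\in C^r$ with $0<r\le1$, there is $C=C(\phi,N)$ with
\begin{equation}\label{eq:holder}
|S(x,\ba)|\le C(1+\|\psi\|),\qquad |S(x,\ba)-S(x',\ba)|\le C(1+\|\psi\|)|x-x'|^r .
\end{equation}

\subsection{Phases and Resonances}

Let $\|\cdot\|_*$ be the dual norm on $\TN^*$. The \emph{phase} of a word $\ba$ at the frequency $\eta\in\R^d$ is the functional $\sigma(x,\ba,\eta)\in\TN^*$ given by
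\[
\sigma(x,\ba,\eta)(\psi)=\eta\cdot S_\psi(x,\ba)=\sum_{i\ge1}(B^{i-1}\eta)\cdot\psi([\ba]_i(x)).
\]
We regard it as a sum of atoms. The $i$-th atom sits at $[\ba]_i(x)\in\Sone$ and has weight $B^{i-1}\eta$. The phase is linear in $\eta$, and the norms of the weights sum to at most $|\eta|/(1-\theta)$. For $\ba\in\A^n$,
\begin{equation}\label{eq:phasecocycle}
\sigma(x,\ba\bb,\eta)=\sigma(x,\ba,\eta)+\sigma(\ba(x),\bb,B^n\eta).
\end{equation}
The number of atoms with weight of norm greater than $1$ is
\[
\mathsf n(\eta)=\min\{n\ge0:\ |B^n\eta|\le1\}.
\]

\begin{definition}
Let $W\subset\TN^*$ be a linear subspace and $L\ge1$. The \emph{resonant set} $\cR_n^k(x,W,L)$ consists of the tuples $(\ba_1,\dots,\ba_k)\in(\A^\infty)^k$ for which there are $\eta_1,\dots,\eta_k\in\R^d$ with
\[
L^{-1}\le|B^n\eta_j|\le L\quad(1\le j\le k),\qquad \dist\Big(\sum_{j=1}^k\sigma(x,\ba_j,\eta_j),\,W\Big)\le L .
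\]
\end{definition}

This set is closed, because the $\eta_j$ range over a compact set.

\subsection{Averages over the Perturbation}

Take the inverse Fourier transform of a smooth bump supported in $\{\|\sigma\|_*\le1/2\}$. Let $w$ be its squared modulus, normalized to have integral $1$. Then $w$ is a Schwartz function on $\TN$. It is real analytic, hence positive almost everywhere. Its Fourier transform is supported in the unit ball, so for every polynomial $P$ on $\TN$,
\begin{equation}\label{eq:vanish}
\int P(\psi)e^{-i\sigma(\psi)}w(\psi)\,d\psi=0\qquad\text{if }\|\sigma\|_*>1 .
\end{equation}
We write $\|X\|_p=(\int|X|^pw\,d\psi)^{1/p}$.

\begin{definition}
A Borel function $f(\ba,\eta,\psi)$ is \emph{$L$-admissible at $x$} if $|f|\le L(1+\|\psi\|)^L$ and, for each $(\ba,\eta)$, it is a finite sum of terms $P(\psi)e^{-i\sigma(\psi)}$ with $P$ a polynomial and $\|\sigma-\sigma(x,\ba,\eta)\|_*\le L$.
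\end{definition}

The basic example is $e^{-i\eta\cdot S(x,\ba)}$ multiplied by a bounded function of $(\ba,\eta)$.

\subsection{Main Results}

For even $k$, the tuples whose words agree in pairs up to length $n$ are resonant for a suitable $L$. They have measure about $\ell^{-kn/2}$. The first theorem says that the whole resonant set is not much larger.

\begin{theorem}\label{thm:1}
Let $k,D\ge1$ and $\eps>0$. For all sufficiently large $N$ and every $L\ge1$ there is $C$ such that, for all $x$, all $n\ge0$ and all $W$ of dimension at most $D$,
\[
\nu^k\big(\cR_n^k(x,W,L)\big)\le
\begin{cases}Ce^{\eps n}\ell^{-n}&\text{if }k=1,\\ Ce^{\eps n}\ell^{-kn/2}&\text{if }k\ge2.\end{cases}
\]
\end{theorem}

The second theorem bounds moments of oscillatory integrals.

\begin{theorem}\label{thm:2}
Let $p\ge2$ be even and $\eps>0$. For all sufficiently large $N$ and every $L\ge1$ there is $C$ with the following property. Let $x\in\R$, let $n\ge0$, let $f$ be $L$-admissible at $x$, and let $\omega$ be a finite Borel measure on $\{|B^n\eta|\le1\}$. Put
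\[
I(\psi)=\iint f(\ba,\eta,\psi)\,d\nu(\ba)\,d\omega(\eta),\qquad V(b)=\sup_{c\in\R^d}\omega\{\eta:|B^b(\eta-c)|\le1\}.
\]
\begin{enumerate}
\item We have $\|I\|_p\le Ce^{\eps n}\max_{0\le b\le n}\ell^{-b}V(b)$.
\item Suppose that $\omega$ is carried by $\{L^{-1}\le|B^n\eta|\le1\}$, and that $V(b)\le Mv^b$ for $0\le b\le n$, where $1\le v\le\ell$. Then $\|I\|_p\le Ce^{\eps n}M(v/\ell)^{n/2}$.
\end{enumerate}
\end{theorem}

The third theorem concerns the energy $F(\eta)=\int_0^1|\widehat{\mu_x}(\eta)|^2dx$, which is a function of $\psi$.

\begin{theorem}\label{thm:3}
For all sufficiently large $N$ and every continuous $\phi$, the following hold.
\begin{enumerate}
\item $\int F(\eta)\,w\,d\psi\le C\ell^{-\mathsf n(\eta)}$ for all $\eta$.
\item Let $\Omega\subset\{|\zeta|>2/(1-\theta)\}$ be a closed ball of positive radius. Then
\[
Y_n=\ell^n\int_\Omega F(B^{-n}\zeta)\,d\zeta=J^n\int_{B^{-n}\Omega}F(\eta)\,d\eta
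\]
converges for almost every $\psi$, and the limit is positive on a set of positive measure.
\end{enumerate}
\end{theorem}

\section{Proof of the Statements in the Introduction}\label{sec:proofs}

In this section we assume Theorems \ref{thm:1}--\ref{thm:3}, and we write $\Delta=\dim_L(A,\ell)$. Parameters are always chosen in the order $\eps$, $p$, $N$. We often use the following fact: if $\|X_n\|_p\le CM_n$, then $\sum_ne^{-\eps n}|X_n|/M_n$ lies in $L^p(w)$, so $X_n=O(e^{\eps n}M_n)$ for almost every $\psi$.

\subsection{Proof of Proposition \ref{prop:upper}}

We recall Falconer's covering argument. Let $\varsigma_1(n)\ge\dots\ge\varsigma_d(n)$ be the singular values of $A^n$. For $k\le s\le k+1$, put $\Phi_n(s)=\varsigma_1(n)\cdots\varsigma_k(n)\varsigma_{k+1}(n)^{s-k}$. This is a weighted geometric mean of $\|\wedge^kA^n\|$ and $\|\wedge^{k+1}A^n\|$. Therefore
\begin{equation}\label{eq:svf}
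\Phi_n(s)\ge\Phi(s)^n,\qquad \Phi_n(s)^{1/n}\to\Phi(s).
\end{equation}
We may assume $\Delta<d$. Take $s\in(\Delta,d)$, $k=\lfloor s\rfloor$ and $t=\varsigma_{k+1}(n)$. By \eqref{eq:cocycle}, $\Lambda_x^\phi$ lies in $\ell^n$ translates of $A^n\Ball(0,C)$. So it is covered by $C\ell^n\Phi_n(s)t^{-s}$ balls of radius $t$. Since $\ell^n\Phi_n(s)\to0$, we get $\DimH\Lambda^\phi_x\le s$. If $\phi$ is Lipschitz, the maps $S_\phi(\cdot,\ba)$ are uniformly Lipschitz. Using the above covers over a $t$-net of $\Sone$, we cover $\Lambda^\phi$ by $C\ell^n\Phi_n(s)t^{-s-1}$ balls of radius $Ct$. Hence $\DimH\Lambda^\phi\le s+1$. \qed

\subsection{From Moments to Uniform Bounds}

Let $Q\subset\R^{d+1}$ be a closed cube. We need Kolmogorov's continuity criterion in the following form.

\begin{lemma}\label{lem:kolm}
Let $f:Q\times\TN\to\C$ be continuous and let $0<\alpha'\le1$. Suppose that $\|f(z)\|_p\le M$ and $\|f(z)-f(z')\|_p\le M|z-z'|^{\alpha'}$ for all $z,z'\in Q$. If $0\le\alpha<\alpha'-(d+1)/p$, then $\big\|\,\|f\|_{C^\alpha(Q)}\big\|_p\le CM$, with $C=C(Q,p,\alpha,\alpha')$.
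\end{lemma}

\begin{proof}
Let $X_j$ be the largest increment of $f$ between neighboring vertices of the $j$-th dyadic grid of $Q$. Then $\|X_j\|_p\le CM2^{j(d+1)/p-j\alpha'}$. Chaining gives $\|f\|_{C^\alpha(Q)}\le|f(z_0)|+C\sum_j2^{j\alpha}X_j$ for any fixed $z_0\in Q$.
\end{proof}

\begin{lemma}\label{lem:sup}
Let $0<r\le1$ and $\eps,c_0>0$. The following holds for all $p$ larger than a constant depending only on $d,r,\eps,c_0$. Let $f_n:Q\times\TN\to\C$ be continuous and $M_n\ge e^{-c_0n}$, and suppose that
\[
\|f_n(z)\|_p\le CM_n,\qquad |f_n(z)-f_n(z')|\le Ce^{c_0n}(1+\|\psi\|)|z-z'|^r .
\]
Then $\|\sup_Q|f_n|\|_p\le C'e^{\eps n}M_n$.
\end{lemma}

\begin{proof}
Put $u=\min\{1,\eps/(2c_0)\}$. Then
\[
\|f_n(z)-f_n(z')\|_p\le CM_n\min\{1,e^{2c_0n}|z-z'|^r\}\le CM_ne^{\eps n}|z-z'|^{ru}.
\]
Lemma \ref{lem:kolm} applies with $\alpha=0$ once $p>(d+1)/(ru)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

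For $0<t\le1$, $b\ge0$ and $c\in\R^d$, we have
\begin{equation}\label{eq:volume}
t^d\,\Leb\{|\eta|\le1/t,\ |B^b(\eta-c)|\le1\}\le2^d\prod_{i=1}^d\min\Big\{1,\frac t{\varsigma_i(b)}\Big\}\le\frac{2^dt^\Delta}{\Phi_b(\Delta)}\le2^d\ell^bt^\Delta .
\end{equation}
Indeed, the set lies in a box with sides $2\min\{1/t,1/\varsigma_i(b)\}$. The last inequality follows from \eqref{eq:svf} and $\ell\Phi(\Delta)\ge1$.

Fix a Schwartz function $g\ge0$ with $g\ge1$ on the unit ball and $g(y)=\int\tilde g(\eta)e^{i\eta\cdot y}d\eta$, where $\tilde g$ is supported in the unit ball. With $t=\theta^n$, put
\[
G_n(x,y)=\int g\Big(\frac{y-y'}t\Big)d\mu_x(y')=t^d\iint\tilde g(t\eta)e^{i\eta\cdot(y-S(x,\ba))}d\nu(\ba)\,d\eta .
\]
Then $\mu_x(\Ball(y,\theta^n))\le G_n(x,y)$. Note that $|\eta|\le1/t$ implies $|B^n\eta|\le1$.

\emph{Part 1.} We have $\int G_n\,d\mu\le Ct^d\int_{|\eta|\le1/t}F(\eta)\,d\eta$. Split this integral according to the value $b\le n$ of $\mathsf n(\eta)$. Theorem \ref{thm:3}(1) and \eqref{eq:volume} give
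\[
\int\Big(\int G_n\,d\mu\Big)w\,d\psi\le C(n+1)\theta^{n\Delta}.
\]
Hence, for almost every $\psi$ and $\mu$-almost every $(x,y)$, we have $\mu_x(\Ball(y,\theta^n))=O(n^3\theta^{n\Delta})$. The maps $S(\cdot,\ba)$ are uniformly Lipschitz, so $\mu(\Ball((x,y),t))\le2t\,\mu_x(\Ball(y,Ct))$ for all $t>0$. The lower local dimension of $\mu$ is therefore at least $1+\Delta$ almost everywhere. Proposition \ref{prop:upper} gives the opposite bound on the dimension.

\emph{Part 2.} We may assume $r\le1$. Apply Theorem \ref{thm:2}(1) with $\omega=t^d\Leb|_{\{|\eta|\le1/t\}}$. By \eqref{eq:volume}, $\|G_n(x,y)\|_p\le Ce^{\eps n}\theta^{n\Delta}$. By \eqref{eq:holder},
\[
|G_n(z)-G_n(z')|\le C\theta^{-n}(1+\|\psi\|)|z-z'|^r\qquad\text{on any cube }Q.
\]
For large $p$, Lemma \ref{lem:sup} then shows that, for almost every $\psi$, $\sup_QG_n=O(e^{3\eps n}\theta^{n\Delta})$ on every cube $Q$. Choose $\eps$ with $e^{3\eps}\theta^\Delta\le\theta^s$. The estimate follows because the attractor is bounded.

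The last assertion of the theorem follows from Part 2, the mass distribution principle and Proposition \ref{prop:upper}. \qed

\subsection{Proof of Theorem \ref{thm:B}}\label{sec:proofB}

We decompose the frequencies according to the dynamics. Let $\beta$ be a smooth even function, supported in the unit ball of $\R^d$ and equal to $1$ near $0$. Put
\[
\chi_0=\beta,\qquad\chi_n(\eta)=\beta(B^n\eta)-\beta(B^{n-1}\eta)\quad(n\ge1).
\]
Then $\sum_n\chi_n=1$. There is $L$ such that, for $n\ge1$, the function $\chi_n$ is supported in the shell
\[
\Sigma_n=\{L^{-1}\le|B^n\eta|\le1\}.
\]
For any fixed $R>\rho(A^{-1})$, we have $|\eta|\le CR^n$ on the support of $\chi_n$.

For a Borel function $h:\A^\infty\to[0,1]$, let $\mu_x^h$ be the image of $h\nu$ under $S(x,\cdot)$. Define on $\R\times\R^d$
\[
\Psi_n^h(x,y)=(2\pi)^{-d}\iint h(\ba)\chi_n(\eta)e^{i\eta\cdot(y-S(x,\ba))}\,d\nu(\ba)\,d\eta .
\]
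We omit $h$ when $h=1$; other choices are needed only for Theorem \ref{thm:C}. For each $x$, the series $\sum_n\Psi_n^h(x,\cdot)$ converges to $\mu_x^h$ in the sense of distributions. So, if it converges locally uniformly, its sum $\Psi^h(x,\cdot)$ is the density of $\mu_x^h$ for \emph{every} $x$.

For $\omega=\Leb|_{\Sigma_n}$ we have $V(b)\le C|\det A|^{-b}$. Since $J>1$, the number $v=|\det A|^{-1}$ lies in $[1,\ell]$. Theorem \ref{thm:2}(2) therefore gives, for admissible $f$,
\begin{equation}\label{eq:shell}
\Big\|\int_{\Sigma_n}\int f\,d\nu\,d\eta\Big\|_p\le Ce^{\eps n}J^{-n/2}.
\end{equation}
The corresponding bounds for the single term $n=0$ are trivial, and we do not mention them again. Recall that $J^{1/2}=\rho(A^{-1})^{s_*}$. Given $s'\in(s,s_*)$, we can thus fix $R$ and $\eps$ with
\begin{equation}\label{eq:choice}
R^{s'}e^{3\eps}<J^{1/2}.
\end{equation}

\paragraph{Regularity along the fibers.} We may assume $r\le1$. Let $\gamma$ be a multi-index with $|\gamma|\le s+1$. After division by $R^{n|\gamma|}$, the integrand of $\partial_y^\gamma\Psi_n^h(z)$ is admissible, with a constant independent of $n$, $h$ and $z$. By \eqref{eq:holder}, on a cube $Q$,
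\begin{equation}\label{eq:crude}
|\partial_y^\gamma\Psi_n^h(z)-\partial_y^\gamma\Psi_n^h(z')|\le C|\det A|^{-n}R^{n(s+2)}(1+\|\psi\|)|z-z'|^r .
\end{equation}
For large $p$, \eqref{eq:shell} and Lemma \ref{lem:sup} give
\begin{equation}\label{eq:uniform}
\big\|\sup_Q|\partial_y^\gamma\Psi_n^h|\big\|_p\le CR^{n|\gamma|}e^{2\eps n}J^{-n/2},
\end{equation}
with $C$ independent of $n$ and $h$.

Take $h=1$. For almost every $\psi$ and every cube $Q$, we get $\sup_Q|\partial_y^\gamma\Psi_n|=O(R^{n|\gamma|}e^{3\eps n}J^{-n/2})$. Interpolate between the orders $\lfloor s\rfloor$ and $\lfloor s\rfloor+1$. Locally uniformly in $x$, the local $C^s$ norms of $\Psi_n(x,\cdot)$ are then $O(R^{ns}e^{3\eps n}J^{-n/2})$, which is summable by \eqref{eq:choice}. So $\Psi=\sum_n\Psi_n$ is a continuous density, with the stated bound on the fibers.

Moreover $|\Psi_n(z)-\Psi_n(z')|\le C\min\{e^{-c_1n},e^{c_2n}|z-z'|^r\}$ for some $c_1,c_2>0$, by the bound just proved and \eqref{eq:crude}. Summing over $n$ shows that $\Psi$ is H\"older continuous.

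\paragraph{Joint regularity.} Now let $r\ge1$ and $s<r$. Increasing $s$ slightly, we may write $s=m+\alpha$ with $m$ an integer and $0<\alpha<1$. Choose $\alpha'\in(\alpha,1)$ with $s'=m+\alpha'<\min\{r,s_*\}$, and then $R$ and $\eps$ as in \eqref{eq:choice}. The function $S(\cdot,\ba)$ is affine in $\psi$. Its Lipschitz and $C^{s'}$ norms are at most $C(1+\|\psi\|)$.

Let $z=(x,y)$ and $|\gamma|\le m$. We have
\[
\partial_z^\gamma e^{i\eta\cdot(y-S(x,\ba))}=P_\gamma(x)\,e^{i\eta\cdot(y-S(x,\ba))},
\]
where $P_\gamma$ is a polynomial of degree at most $m$ in the coordinates of $\eta$ and in the numbers $\eta\cdot\partial_x^jS(x,\ba)$, $1\le j\le m$. In particular $P_\gamma$ is a polynomial in $\psi$. For $\eta\in\Sigma_n$, its $C^{\alpha'}$ norm in $x$ is at most $CR^{nm}(1+\|\psi\|)^m$. So \eqref{eq:shell} gives
\begin{equation}\label{eq:deriv}
\|\partial^\gamma\Psi_n(z)\|_p\le CR^{nm}e^{\eps n}J^{-n/2}.
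\end{equation}
Suppose that $|z-z'|\le R^{-n}$. The difference between the integrands at $z$ and at $z'$ is bounded by
\[
C(1+\|\psi\|)^{m+1}R^{nm}\big(|z-z'|^{\alpha'}+R^n|z-z'|\big)\le C(1+\|\psi\|)^{m+1}R^{ns'}|z-z'|^{\alpha'}.
\]
Also $\|\sigma(x',\ba,\eta)-\sigma(x,\ba,\eta)\|_*\le C|\eta||x-x'|\le C$. Hence this difference, divided by $R^{ns'}|z-z'|^{\alpha'}$, is admissible at $x$ with a uniform constant. By \eqref{eq:shell},
\[
\|\partial^\gamma\Psi_n(z)-\partial^\gamma\Psi_n(z')\|_p\le CR^{ns'}e^{\eps n}J^{-n/2}|z-z'|^{\alpha'}.
\]
For $|z-z'|>R^{-n}$ the same bound follows from \eqref{eq:deriv}. Take $p>(d+1)/(\alpha'-\alpha)$. Lemma \ref{lem:kolm} gives
\[
\big\|\,\|\Psi_n\|_{C^s(Q)}\big\|_p\le CR^{ns'}e^{\eps n}J^{-n/2},
\]
and this is summable. For almost every $\psi$, the series $\sum_n\Psi_n$ thus converges in $C^s$ on every cube. Its sum is periodic in $x$ and compactly supported in $y$, so it lies in $C^s(\Sone\times\R^d)$. \qed

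\subsection{Proof of Theorem \ref{thm:C}}

Let $\cO$ be the set of continuous $\phi$ for which there are $n\ge1$ and an open ball $U$, with $\overline U\subset(0,1)\times\R^d$, such that
\begin{equation}\label{eq:cover}
\text{for each }(x,y)\in\overline U\text{ there is }\bv\in\A^n\text{ with }\big(\bv(x),A^{-n}(y-S_\phi(x,\bv))\big)\in U .
\end{equation}
By compactness of $\overline U$, this condition is open in $C^0$. Iterating it, we find words $\bv_j\in\A^n$ and a bounded sequence $y_j$ with $y=S_\phi(x,\bv_1\cdots\bv_j)+A^{nj}y_j$. Letting $j\to\infty$ gives $U\subset\Lambda^\phi$. It remains to show that $\phi+\psi\in\cO$ for almost every $\psi$, when $\phi\in C^r$ and $r>0$.

Keep the parameters of \eqref{eq:uniform}. For $\bc\in\A^j$ and $m\ge1$, let $h=h_{\bc,m}$ be the indicator of $\{a_{m+1}\cdots a_{m+j}=\bc\}$. It is independent of $S(x,[\ba]_m)$, which differs from $S(x,\ba)$ by at most $C\theta^m(1+\|\psi\|)$. Therefore
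\[
|\Psi_n^{h}-\ell^{-j}\Psi_n|\le C_n\theta^m(1+\|\psi\|).
\]
The bounds \eqref{eq:uniform} with $\gamma=0$ are summable in $n$ and uniform in $h$. It follows that
\[
\big\|\sup_Q|\Psi^{h_{\bc,m}}-\ell^{-j}\Psi|\big\|_p\to0\qquad(m\to\infty).
\]
So, for almost every $\psi$, all the functions $\Psi^{h_{\bc,m}}$ are continuous densities and, by Fatou's lemma,
\begin{equation}\label{eq:mixing}
\liminf_{m\to\infty}\ \sup_Q|\Psi^{h_{\bc,m}}-\ell^{-j}\Psi|=0\qquad\text{for every word $\bc$ and every cube }Q.
\end{equation}

Fix such a $\psi$. Choose an open ball $U$ with $\overline U\subset(0,1)\times\R^d$ and $\Psi>0$ on $\overline U$. Its center has the form $(x_0,S(x_0,\bb))$ with $\bb\in\A^\infty$. Take $k$ so large that
\[
(x',S(x',\bb'))\in U\qquad\text{whenever }|x'-x_0|\le\ell^{-k}\text{ and }[\bb']_k=[\bb]_k .
\]
Pick $\bu\in\A^k$ with $x_0\in\bu([0,1])$, and let $\bc=\bu[\bb]_k$. By \eqref{eq:mixing} there is $m$ such that $\Psi^h>0$ on $\overline U$, where $h=h_{\bc,m}$.

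Let $(x,y)\in\overline U$. Then $y$ is in the support of $\mu_x^h$. So $y=S(x,\bv\bb')$, where $\bv\in\A^{m+k}$ ends with $\bu$ and $[\bb']_k=[\bb]_k$. We have $\bv(x)\in\bu([0,1])$, and by \eqref{eq:cocycle}
\[
\big(\bv(x),A^{-(m+k)}(y-S(x,\bv))\big)=\big(\bv(x),S(\bv(x),\bb')\big)\in U .
\]
This is \eqref{eq:cover} for $\phi+\psi$. Density of $\cO\cap C^r$ follows for $r>0$. It follows for $r=0$ because $C^1$ is dense in $C^0$. \qed

\subsection{Proof of Theorems \ref{thm:D} and \ref{thm:E}}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Assume $r\le1$. Choose $R>\rho(A^{-1})$ and $\eps>0$ with $R^\kappa e^{3\eps}<\ell^{1/2}$. On the cube $[-1,1]^{d+1}$ put
\[
f_n(x,\zeta)=\chi_n(B^{-n}\zeta)\,\widehat{\mu_x}(B^{-n}\zeta).
\]
Theorem \ref{thm:2}(2), with $\omega$ a Dirac mass and $v=1$, gives $\|f_n(x,\zeta)\|_p\le Ce^{\eps n}\ell^{-n/2}$. By \eqref{eq:holder}, the $r$-H\"older constant of $f_n$ is at most $CR^n(1+\|\psi\|)$. For large $p$, Lemma \ref{lem:sup} shows that, for almost every $\psi$,
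\[
\sup_{x,\eta}|\chi_n(\eta)\widehat{\mu_x}(\eta)|=O(e^{3\eps n}\ell^{-n/2})=O(R^{-\kappa n}).
\]
Sum over the $n$ with $\chi_n(\eta)\ne0$. All of them satisfy $|\eta|\le CR^n$, so we obtain \eqref{eq:decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
Suppose that a property is prevalent in $C^r$, and let $E\subset C^r$ be a finite-dimensional subspace. By Fubini's theorem there is $\phi$ such that the property holds at almost every point of $\phi+E$. It therefore suffices to find $E$ such that the property fails on a set of positive measure in every translate of $E$.

For items 1 and 3, take $E=\TN$ with $N$ as in Theorem \ref{thm:3}. Let $e\in\C^d$ be an eigenvector of $A$ whose eigenvalue $\lambda$ has the smallest modulus, so that $|\lambda|^{-1}=\rho(A^{-1})$. Choose a small closed ball $\Omega\subset\{|\zeta|>2/(1-\theta)\}$ on which $\zeta\cdot e\ne0$ and for which $\theta\max_\Omega|\zeta|<\min_\Omega|\zeta|$. The sets $B^{-n}\Omega$ are then pairwise disjoint. Since $(B^{-n}\zeta)\cdot e=\lambda^{-n}\,\zeta\cdot e$, we have $|\eta|\ge c\,\rho(A^{-1})^n$ on $B^{-n}\Omega$, for some $c>0$.

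By Theorem \ref{thm:3}(2), $\lim Y_n>0$ for a set of $\psi$ of positive measure. For these $\psi$, if $J>1$,
\[
\int F(\eta)|\eta|^{2s_*}d\eta\ge c^{2s_*}\sum_n\rho(A^{-1})^{2ns_*}J^{-n}Y_n=c^{2s_*}\sum_nY_n=\infty .
\]
This proves item 1. The bound \eqref{eq:decay} would give $Y_n\le C\ell^n\rho(A^{-1})^{-2\kappa n}$, which tends to $0$ if $\kappa>\kappa_*$. This proves item 3.

For item 2, let $\mathcal Lu(x)=\ell^{-1}\sum_{a\in\A}u(a(x))$. By \eqref{eq:cocycle}, the barycenter $m(x)=\int y\,d\mu_{\phi,x}(y)$ satisfies $\mathcal L\phi=m-A\mathcal Lm$. If the density is $C^s$, then so is $m$, and hence so is $\mathcal L\phi$. Take $u\in C^r\setminus C^s$, and let $E$ be the line spanned by $u\circ\tau$. Since $\mathcal L(u\circ\tau)=u$, each translate of $E$ contains at most one function with a $C^s$ density.
\end{proof}

\section{Counting Resonances}\label{sec:count}

We prove Theorem \ref{thm:1} by revealing the words in blocks of bounded length $q$. The degree $N$ is chosen after $q$. This allows trigonometric polynomials to separate the atoms of a single block, however large $n$ is.

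\subsection{A Single Block}

\begin{lemma}\label{lem:block}
Let $k,D'\ge1$ and $C_1>0$. There is $C_2\ge1$ such that, for every $q\ge1$ and all sufficiently large $N$, the following holds. Let $x_1,\dots,x_k\in\R$, let $0\le q_1,\dots,q_k\le q$, and let $W'\subset\TN^*$ have dimension at most $D'$. Let $\cU$ be the set of $U=(\bu_1,\dots,\bu_k)\in\prod_j\A^{q_j}$ for which there are $\zeta_1,\dots,\zeta_k\in\R^d$ with
\[
|\zeta_j|\le\theta^{-q},\qquad|B^{q_j-1}\zeta_j|\ge1\ \text{ if }q_j\ge1,\qquad\dist\Big(\sum_j\sigma(x_j,\bu_j,\zeta_j),W'\Big)\le C_1 .
\]
Then $\#\cU\le C_2q^k\ell^{(q_1+\dots+q_k)/2}$. If $k=1$, then $\#\cU\le C_2q$.
\end{lemma}

\begin{proof}
Fix an integer $K\ge1$ with $\theta^{-K}>(D'+1)C_1+1$. Put $\delta=\ell^{-q}/3$, and assume that $N$ is so large that
\begin{equation}\label{eq:N}
\cos^{2N}(\pi\delta)\,\frac{(D'+1)k\,\theta^{-q}}{1-\theta}\le1 .
\end{equation}
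Distances between atoms are measured in $\Sone$.

\emph{Step 1: replacing $W'$ by a finite set.} For each $U\in\cU$ fix vectors $\zeta_j$ as in the statement. Put $\sigma_U=\sum_j\sigma(x_j,\bu_j,\zeta_j)$, and choose $\xi_U\in W'$ with $\|\sigma_U-\xi_U\|_*\le C_1$. Among the bases of $\operatorname{span}\{\xi_U:U\in\cU\}$ made of vectors $\xi_U$, take one of maximal volume, say $\xi_{U_1},\dots,\xi_{U_m}$ with $0\le m\le D'$. By Cramer's rule, each $\xi_U$ equals $\sum_ic_i\xi_{U_i}$ with $|c_i|\le1$. Hence
\begin{equation}\label{eq:spanner}
\Big\|\sigma_U-\sum_ic_i\sigma_{U_i}\Big\|_*\le(D'+1)C_1 .
\end{equation}
Let $Z\subset\Sone$ be the set of positions of the atoms of $\sigma_{U_1},\dots,\sigma_{U_m}$. It does not depend on $U$, and $\#Z\le D'kq$.

\emph{Step 2: a heavy atom cannot be isolated.} Fix $U\in\cU$. For $1\le t\le q_j$, write $z_{j,t}=[\bu_j]_t(x_j)$. If $q_j>K$, put $t_j=q_j-K$. The atom at $z_{j,t_j}$ has weight $B^{t_j-1}\zeta_j$, whose norm is at least $\theta^{-K}$. We claim that $z_{j,t_j}$ is within $\delta$ of a point of $Z$, or of a point $z_{j',t}$ with $(j',t)\ne(j,t_j)$.

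Suppose not. Let $e$ be the unit vector in the direction of $B^{t_j-1}\zeta_j$, and put
\[
\psi(z)=\cos^{2N}\big(\pi(z-z_{j,t_j})\big)\,e .
\]
Then $\psi\in\TN$ and $\|\psi\|=1$. Evaluate the functional in \eqref{eq:spanner} at $\psi$. The chosen atom contributes at least $\theta^{-K}$. All other atoms are at distance more than $\delta$, so by \eqref{eq:N} they contribute at most $1$ in absolute value. This contradicts \eqref{eq:spanner} and the choice of $K$.

\emph{Step 3: encoding.} By Step 2 we can give each index $j$ a label of one of four kinds:
\begin{enumerate}
\item[(a)] a blank, if $q_j\le K$;
\item[(b)] a point of $Z$ within $\delta$ of $z_{j,t_j}$;
\item[(c)] a pair $(j,t)$ with $t\ne t_j$ and $z_{j,t}$ within $\delta$ of $z_{j,t_j}$;
\item[(d)] a pair $(j',t)$ with $j'\ne j$ and $z_{j',t}$ within $\delta$ of $z_{j,t_j}$.
\end{enumerate}
Record the labels and the last $\min\{K,q_j\}$ letters of each $\bu_j$. The number of possible records is at most
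\[
\big(1+(D'+1)kq\big)^k\ell^{kK}\le C_2q^k .
\]
We now fix a record and count the tuples that have it.

In case (a), the word $\bu_j$ is known. The points $\bv(x_j)$, $\bv\in\A^{t_j}$, are $3\delta$-separated, so a point within $\delta$ of $z_{j,t_j}$ determines $[\bu_j]_{t_j}$. Thus $\bu_j$ is known in case (b), and it is determined by $\bu_{j'}$ in case (d).

In case (c), let $t^+=\max\{t,t_j\}$, $i=|t-t_j|\ge1$ and $z=z_{j,t^+}$. Then $\tau^{t^+}z=x_j$, and $(\ell^i-1)z$ is within $\delta$ of $0$. Suppose that $z'$ has the same two properties. Then $z-z'$ lies in the group $\ell^{-t^+}\Z/\Z$. The element $(\ell^i-1)(z-z')$ of this group is within $2\delta<\ell^{-t^+}$ of $0$, so it vanishes. As $\ell^i-1$ is coprime to $\ell$, we get $z=z'$. So $\bu_j$ is known in case (c) too.

Draw an arrow $j\to j'$ for each label of kind (d). There are no loops, and at most one arrow leaves each vertex. The cycles are therefore disjoint and have length at least $2$. In each cycle mark one vertex $j$ for which $q_j$ is smallest. Following the arrows from any vertex, we reach either a marked vertex or a vertex whose word is known. So $U$ is determined by the words at the marked vertices. Their total length is at most $\frac12\sum_jq_j$. If $k=1$, there are no marked vertices.
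\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}

Since $A$ need not be conformal, the weights of different words may decay at different rates. We therefore cut the words at equal weights, not at equal lengths.

Let $(\ba_1,\dots,\ba_k)\in\cR_n^k(x,W,L)$. Dividing the frequencies by $L$, we obtain $\eta_1,\dots,\eta_k$ with
\[
L^{-2}\le|B^n\eta_j|\le1,\qquad\dist\Big(\sum_j\sigma(x,\ba_j,\eta_j),W\Big)\le1 .
\]
Then $\mathsf n(\eta_j)\ge n-n_0$, with $n_0$ depending only on $L$ and $\theta$. Also $|\eta_j|\le\theta^{-\Gamma n}$, where $\Gamma=\log\|B^{-1}\|/\log(1/\theta)$.

Fix $q\ge1$, and put $\Theta=\theta^{-q}$ and $H=\lceil\Gamma n/q\rceil$. For $0\le h\le H$ define
\[
i_j(h)=\min\{i\ge0:\ |B^i\eta_j|\le\Theta^h\}.
\]
Then $i_j(H)=0$, $i_j(0)=\mathsf n(\eta_j)$, and $0\le i_j(h)-i_j(h+1)\le q$. Call the array $(i_j(h))$ the \emph{profile} of $(\eta_j)$. There are at most $(q+1)^{kH}$ profiles.

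Fix a profile, and consider the resonant tuples that admit frequencies $(\eta_j)$ as above with this profile. Let $\mathcal P_h$ be the set of their tuples of prefixes $([\ba_j]_{i_j(h)})_{j}$. The set $\mathcal P_H$ has at most one element. We bound the number of extensions $(\bv_j\bu_j)_j\in\mathcal P_h$ of a given $(\bv_j)_j\in\mathcal P_{h+1}$. Here $\bu_j$ has length $q_j=i_j(h)-i_j(h+1)$. Put
\[
x_j=\bv_j(x),\qquad W'=W+\sum_j\{\sigma(x,\bv_j,\eta):\eta\in\R^d\}.
\]
These data do not depend on the extension, and $\dim W'\le D+kd$.

Given an extension, take a tuple $(\ba_j)$ and frequencies $(\eta_j)$ that produce it. Set $\zeta_j=\Theta^{-h}B^{i_j(h+1)}\eta_j$. By the definition of the profile, $|\zeta_j|\le\theta^{-q}$, and $|B^{q_j-1}\zeta_j|>1$ if $q_j\ge1$. By \eqref{eq:phasecocycle},
\[
\big\|\sigma(x,\ba_j,\eta_j)-\sigma(x,\bv_j,\eta_j)-\Theta^h\sigma(x_j,\bu_j,\zeta_j)\big\|_*\le\frac{|B^{i_j(h)}\eta_j|}{1-\theta}\le\frac{\Theta^h}{1-\theta}.
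\]
Summing over $j$ and dividing by $\Theta^h\ge1$, we find
\[
\dist\Big(\sum_j\sigma(x_j,\bu_j,\zeta_j),W'\Big)\le C_1:=1+\frac k{1-\theta}.
\]
So Lemma \ref{lem:block} applies with $D'=D+kd$. There are at most $C_2q^k\ell^{\sum_jq_j/2}$ extensions, where $C_2$ does not depend on $q$ or $L$.

Multiplying over $h$ gives $\#\mathcal P_0\le(C_2q^k)^H\ell^{\sum_ji_j(0)/2}$. Each element of $\mathcal P_0$ defines a cylinder of measure $\ell^{-\sum_ji_j(0)}$, and $i_j(0)\ge n-n_0$. Summing over the profiles, we obtain
\[
\nu^k\big(\cR_n^k(x,W,L)\big)\le\big(C_2q^k(q+1)^k\big)^{1+\Gamma n/q}\,\ell^{-k(n-n_0)/2}.
\]
For $k=1$, the second bound of Lemma \ref{lem:block} replaces the last factor by $\ell^{-(n-n_0)}$. Finally, choose $q$ with $\frac\Gamma q\log\big(C_2q^k(q+1)^k\big)\le\eps$, and then $N$ as in Lemma \ref{lem:block}. \qed

\section{Proof of Theorem \ref{thm:2}}\label{sec:moments}

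We take $N$ so large that Theorem \ref{thm:1} holds for $k=1$ and $k=p$, with $D=pd$ and with $\eps/2$ in place of $\eps$.

\subsection{Expansion of the Moment}

Write $|I|^p=I^{p/2}\bar I^{p/2}$ as an integral over $p$ words and $p$ frequencies, and integrate first in $\psi$. The inner integral is bounded by a constant depending only on $N$, $p$ and $L$. Put $L'=pL+1$. By admissibility and \eqref{eq:vanish}, the inner integral vanishes unless
\begin{equation}\label{eq:resonance}
\Big\|\sum_{j=1}^p(-1)^j\sigma(x,\ba_j,\eta_j)\Big\|_*\le L' .
\end{equation}
For $\vec\ba=(\ba_1,\dots,\ba_p)$, let $E(\vec\ba)$ be the set of $(\eta_1,\dots,\eta_p)$ that satisfy \eqref{eq:resonance}. Then
\begin{equation}\label{eq:expansion}
\|I\|_p^p\le C\int\omega^p\big(E(\vec\ba)\big)\,d\nu^p(\vec\ba).
\end{equation}

\subsection{Branching Depths}

Given $\vec\ba$, define
\[
W_j=\sum_{i<j}\{\sigma(x,\ba_i,\eta):\eta\in\R^d\},\qquad K_j=\{\eta:\ \dist(\sigma(x,\ba_j,\eta),W_j)\le2L'\}.
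\]
Then $\dim W_j\le pd$, and $K_j$ is convex and contains $0$. Let $b_j$ be the least $b\in\{0,\dots,n-1\}$ with $K_j\subset\{|B^b\eta|\le1\}$, and put $b_j=n$ if there is none. One can think of $b_j$ as the depth at which $\ba_j$ separates from the earlier words. It depends only on $\ba_1,\dots,\ba_j$.

For $1\le b\le n$, we have $b_j\ge b$ if and only if there are $\eta_1,\dots,\eta_j$ with
\begin{equation}\label{eq:depth}
|B^{b-1}\eta_j|>1,\qquad\Big\|\sum_{i\le j}\sigma(x,\ba_i,\eta_i)\Big\|_*<2L' .
\end{equation}
The second inequality can be made strict by shrinking the frequencies slightly. The condition is open in $\vec\ba$, so $b_j$ is a Borel function.

\begin{lemma}\label{lem:depths}
For every $\vec\ba$ we have $\omega^p(E(\vec\ba))\le\prod_jV(b_j)$. Moreover, for all $\beta_1,\dots,\beta_p\in\{0,\dots,n\}$,
\[
\nu^p\{b_j=\beta_j\text{ for all }j\}\le Ce^{p\eps n/2}\ell^{-(\beta_1+\dots+\beta_p)}.
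\]
\end{lemma}

\begin{proof}
Every point of $E(\vec\ba)$ satisfies the $p$ conditions
\[
\dist\Big(\sum_{i\ge j}(-1)^i\sigma(x,\ba_i,\eta_i),W_j\Big)\le L',\qquad1\le j\le p .
\]
The $j$-th condition involves only $\eta_j,\dots,\eta_p$. Fix $\eta_{j+1},\dots,\eta_p$. Any two solutions $\eta_j$ differ by an element of $K_j$. If $b_j<n$, the solutions therefore have $\omega$-measure at most $V(b_j)$. If $b_j=n$, the same holds because $V(n)$ is the total mass of $\omega$. Integrating in $\eta_1$, then in $\eta_2$, and so on, gives the first bound.

Now fix $\ba_1,\dots,\ba_{j-1}$, and hence $W_j$. Suppose that $b_j\ge b\ge1$. Shrink the frequencies in \eqref{eq:depth} until $|B^{b-1}\eta_j|=1$. This shows that $\ba_j\in\cR_{b-1}^1(x,W_j,2L')$. By Theorem \ref{thm:1}, such words $\ba_j$ have measure at most $Ce^{\eps n/2}\ell^{-b}$. This bound is trivial for $b=0$. Integrating in $\ba_p$, then in $\ba_{p-1}$, and so on, gives the second bound.
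\end{proof}

\subsection{Conclusion of the Proof}

Split the integral in \eqref{eq:expansion} according to the $(n+1)^p$ values of $(b_1,\dots,b_p)$. Lemma \ref{lem:depths} gives
\[
\|I\|_p^p\le C(n+1)^pe^{p\eps n/2}\Big(\max_{0\le b\le n}\ell^{-b}V(b)\Big)^p .
\]
This proves part 1.

In part 2, only tuples in $\cR_n^p(x,\{0\},L')$ contribute to \eqref{eq:expansion}. By Theorem \ref{thm:1}, they have measure at most $Ce^{\eps n/2}\ell^{-pn/2}$. We combine this with Lemma \ref{lem:depths} and write $u=b_1+\dots+b_p$. This gives
\[
\|I\|_p^p\le C(n+1)^pe^{p\eps n/2}M^p\max_{u\ge0}\ v^u\min\{\ell^{-u},\ell^{-pn/2}\}.
\]
Since $1\le v\le\ell$, the expression under the maximum is non-decreasing for $u\le pn/2$ and non-increasing for $u\ge pn/2$. The maximum is therefore $(v/\ell)^{pn/2}$, which proves part 2. \qed

\section{Proof of Theorem \ref{thm:3}}\label{sec:energy}

\subsection{Words with Different First Letters}

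Put $\eta_0=2/(1-\theta)$. The next lemma is a version of the transversality with respect to parameters used in \cite{Tsu}.

\begin{lemma}\label{lem:separation}
For all sufficiently large $N$, all $x$ and $\eta$, and all $\ba,\bb\in\A^\infty$ with $a_1\ne b_1$,
\[
\|\sigma(x,\ba,\eta)-\sigma(x,\bb,\eta)\|_*\ge|\eta|/\eta_0 .
\]
\end{lemma}

\begin{proof}
Choose $G\ge1$ with $2\theta^G/(1-\theta)\le(1-\theta)/4$. For $\delta>0$, let $\Pi_\delta$ be the set of $z\in\Sone$ such that $\tau^iz$ is within $2\ell^G\delta$ of $z$ for some $1\le i\le G$. The map $\tau$ is injective on its periodic points, and distinct points with the same image are at least $1/\ell$ apart. By compactness, $\tau$ is injective on $\Pi_\delta$ for some $\delta<1/(2\ell)$. Take $N$ so large that $2\cos^{2N}(\pi\delta)/(1-\theta)\le(1-\theta)/4$.

The points $[\ba]_1(x)$ and $[\bb]_1(x)$ are distinct and have the same image. Exchanging the two words if necessary, we may assume that $z=[\ba]_1(x)\notin\Pi_\delta$. Then, for any word $\bc$, at most one of the points $[\bc]_i(x)$ with $1\le i\le G$ is within $\delta$ of $z$. For $\ba$, this point is $z$ itself. For $\bb$, if there is such a point, its index is at least $2$.

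For $\eta\ne0$, evaluate $\sigma(x,\ba,\eta)-\sigma(x,\bb,\eta)$ at $\cos^{2N}(\pi(\cdot-z))\,\eta/|\eta|$. The first atom of $\ba$ contributes $|\eta|$. The nearby atom of $\bb$, if any, contributes at most $\theta|\eta|$ in absolute value. The atoms of index greater than $G$ contribute at most $(1-\theta)|\eta|/4$, and so do the atoms at distance more than $\delta$ from $z$. The total is at least $(1-\theta)|\eta|/2$.
\end{proof}

\subsection{Convergence of the Energy}

Write $|\widehat{\mu_x}(\eta)|^2$ as an integral over pairs of words. By \eqref{eq:cocycle}, the pairs with $a_1=b_1$ contribute $\ell^{-2}\sum_{a\in\A}|\widehat{\mu_{a(x)}}(B\eta)|^2$. Integrating in $x$ gives
\begin{equation}\label{eq:recursion}
F(\eta)=\ell^{-1}F(B\eta)+\int_0^1X(x,\eta)\,dx,\qquad X(x,\eta)=\iint_{a_1\ne b_1}e^{-i\eta\cdot(S(x,\ba)-S(x,\bb))}\,d\nu\,d\nu .
\end{equation}
By Lemma \ref{lem:separation} and \eqref{eq:vanish}, $\int X(x,\eta)\,w\,d\psi=0$ when $|\eta|>\eta_0$. Hence the mean $\bar F=\int Fw\,d\psi$ satisfies
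\begin{equation}\label{eq:mean}
\bar F(\eta)=\ell^{-1}\bar F(B\eta)\qquad\text{for }|\eta|>\eta_0 .
\end{equation}
We can iterate this $\mathsf n(\eta)-O(1)$ times. Since $\bar F\le1$, part 1 follows.

For part 2, \eqref{eq:mean} shows that $\int Y_nw\,d\psi$ does not depend on $n$. It is positive, because $\widehat{\mu_x}$ is a non-zero real analytic function and cannot vanish identically on $\Omega$. By \eqref{eq:recursion},
\[
Y_n-Y_{n-1}=J^n\int_0^1X_n(x)\,dx,\qquad X_n(x)=\int_{B^{-n}\Omega}X(x,\eta)\,d\eta .
\]
By \eqref{eq:vanish}, $\|X_n(x)\|_2^2$ is at most the $\nu^4\times\Leb^2$-measure of the set of $(\ba,\bb,\ba',\bb',\eta,\eta')$ such that $a_1\ne b_1$, both $\eta$ and $\eta'$ lie in $B^{-n}\Omega$, and
\[
\|\sigma(x,\ba,\eta)-\sigma(x,\bb,\eta)-\sigma(x,\ba',\eta')+\sigma(x,\bb',\eta')\|_*\le1 .
\]
Fix $\eps>0$ with $e^\eps|\det A|<1$, and take $N$ so large that Theorem \ref{thm:1} applies with $k=4$. The quadruples of words that occur have measure at most $Ce^{\eps n}\ell^{-2n}$. The frequency $\eta'$ ranges over a set of volume $C|\det A|^{-n}$. Once the words and $\eta'$ are fixed, Lemma \ref{lem:separation} confines $\eta$ to a set of diameter at most $2\eta_0$. Therefore
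\[
\|Y_n-Y_{n-1}\|_2^2\le CJ^{2n}e^{\eps n}\ell^{-2n}|\det A|^{-n}=C\big(e^\eps|\det A|\big)^n .
\]
So $\sum_n\|Y_n-Y_{n-1}\|_2<\infty$, and $Y_n$ converges in $L^2(w)$ and almost everywhere. The limit has the same positive mean as each $Y_n$. It is therefore positive on a set of positive measure. \qed

\end{document}
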